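\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hypothesis}{Hypothesis}
\newcommand{\df}{\mathrm{df}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}

\title{Effective degrees of freedom and the limits of\\ efficient sparse regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How well can a fast algorithm estimate a $k$-sparse coefficient vector when the $p$ features have strong principal components? We study factor designs with Gaussian loadings and an arbitrary spectrum. The answer is the squared error $\tau$ at which the ridge degrees of freedom $\sum_i\tau\omega_i/(\sigma^2+\tau\omega_i)$ reach $2k\log(p/k)$. A convex method guided by the principal components attains this threshold, with the sharp constant and no restricted eigenvalue condition. In the other direction, we give a polynomial-time reduction that simulates regression with any spectrum and any noise level from noiseless Gaussian measurements. It uses essentially one measurement per degree of freedom. Thus an efficient method that beats the threshold for even one spectrum would beat the $2k\log(p/k)$ barrier of noiseless compressed sensing, which is believed to be impossible. The reduction is unconditional and applies to every class of signals.
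\end{abstract}

\section{Introduction}

Consider the linear model
\begin{equation}\label{eq:model}
y=X\beta^*+\sigma w,\qquad X\in\R^{n\times p},\quad w\sim N(0,I_n),
\end{equation}
where $\beta^*$ has at most $k$ nonzero entries. The standard fast-rate guarantees for the lasso \cite{Ti96} depend on a restricted eigenvalue of $X$. They deteriorate when a few principal components (PCs) carry most of the variance, as often happens with wide data.

Tay, Friedman and Tibshirani \cite{TFT} proposed to exploit these components. Their pcLasso adds to the lasso a penalty $\beta^TVZV^T\beta$, where $V$ holds the right singular vectors of $X$ and $Z$ is a particular diagonal matrix. They gave error bounds that need no restricted eigenvalue condition, and asked whether their $Z$ is optimal. Behind this lies a broader question. \emph{Given the spectrum of the design, what is the smallest error that any practical method can guarantee, and how should it use the PCs?}

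In this paper we answer the question for designs whose columns are independent $N(0,\Omega)$ vectors, with no assumption on $\Omega$. Let $\omega_1\ge\dots\ge\omega_n\ge0$ be the eigenvalues of $\Omega$, and define
\begin{equation}\label{eq:df}
\df(\tau)=\sum_{i=1}^n\frac{\tau\omega_i}{\sigma^2+\tau\omega_i},\qquad L=2k\log(p/k).
\end{equation}
The best squared $\ell_2$ error in polynomial time is governed by the equation $\df(\tau)=L$, in the following sense.
\begin{itemize}
\item If $\df(\tau)\ge(1+\eta)L$, a convex program has error at most $\tau$ (Theorem~\ref{thm:upper}). The ordinary lasso, with $\lambda$ read off the spectrum, comes within a factor $2$ in degrees of freedom (Theorem~\ref{thm:lasso}).
\item Regression with $\norm{\beta^*}_2^2=\tau$ can be simulated from $(1+\eta)\df(\tau)+O(1)$ noiseless measurements (Theorem~\ref{thm:reduction}). This is our main result.
\item So if $\df(\tau)\le(1-\eta)L$, no efficient method has worst-case error appreciably below $\tau$, unless the threshold $L$ for noiseless recovery can be beaten (Corollary~\ref{cor:main}).
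\end{itemize}
The last statement rests on an unproved hardness hypothesis. Some such hypothesis is needed, because exhaustive search can do exponentially better (Proposition~\ref{prop:subset}).

For $\Omega=I$, sharp error formulas for the lasso are due to Donoho, Maleki and Montanari \cite{DMM} and to Oymak, Thrampoulidis and Hassibi \cite{OTH}. For rotationally invariant designs in the proportional regime, Gerbelot, Abbara and Krzakala \cite{GAK} computed the risk of convex estimators. Tan, Yang and Rush \cite{TYR} recently gave lower bounds for convex regularization that depend on the limiting spectrum. Those results concern particular estimators or classes of estimators. Ours concern all polynomial-time algorithms and require no limiting spectrum.

Many methods adjust the lasso for leading PCs or latent factors \cite{JR,CHL,CBM,KKMR}. The estimator in Theorem~\ref{thm:upper} is the lava of Chernozhukov, Hansen and Liao \cite{CHL}, which \'Cevid, B\"uhlmann and Meinshausen \cite{CBM} studied as a spectral transform. What we add is its tuning and its sharp threshold for every spectrum.

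Earlier reductions for sparse regression construct special hard designs \cite{ZWJ,GVV,BDT}, while ours maps to every prescribed spectrum. Random rotations were used in reductions by Brennan and Bresler \cite{BB}. Bresler and Harbuzova \cite{BH} trade sample size against noise for $k$-XOR.

Section~\ref{sec:designs} describes the model and gives examples. Section~\ref{sec:upper} presents the error bounds and Section~\ref{sec:lower} the reduction. A discussion follows, and the proofs are in the Appendix.

\section{Designs with an arbitrary spectrum}\label{sec:designs}

Throughout, $X=\Omega^{1/2}G$, where $G$ has independent $N(0,1)$ entries and is independent of $w$. An example is the factor model $X=F\Lambda+E$, where the loadings $\Lambda$ and the idiosyncratic terms $E$ are standard Gaussian and $F$ is any fixed matrix. Then $\Omega=FF^T+I$. The factors may be as many and as strong as we like.

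Since $\E XX^T=p\Omega$, the quantity $\df(\tau)$ is the population version of the degrees of freedom of ridge regression with penalty $p\sigma^2/\tau$. It increases continuously from $0$ toward $\mathrm{rank}(\Omega)$. Write $\tau(d)$ for the solution of $\df(\tau)=d$. Here are three examples.
\begin{itemize}
\item \emph{No factors.} If $\Omega=I_n$ and $n>L$, then $\tau(L)=\sigma^2L/(n-L)$, the familiar lasso formula.
\item \emph{Strong factors.} If $m<L<n$, the first $m$ eigenvalues tend to infinity and the rest equal $1$, then $\tau(L)\to\sigma^2(L-m)/(n-L)$. Each factor pays for one of the $L$ dimensions.
\item \emph{Power law.} If $\omega_i=i^{-\nu}$ with $\nu>1$ and $n\gg L\to\infty$, then $\tau(L)\sim\sigma^2\{(\nu/\pi)\sin(\pi/\nu)L\}^{\nu}$.
\end{itemize}
In the last example the columns have squared norm of order $1$. But $k$ given columns have a unit-norm combination with squared norm $O_P(k^{1-\nu})$: take it to vanish on the first $k-1$ eigendirections. So the restricted eigenvalue tends to zero.

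\section{Bounds on $\ell_2$ and prediction error}\label{sec:upper}

\subsection{A lasso guided by the principal components}

Let $(\hat\beta,\hat b)$ minimize
\begin{equation}\label{eq:lava}
\tfrac12\norm{y-X(\beta+b)}_2^2+\frac{p\sigma^2}{2\tau}\norm{b}_2^2+\lambda\norm{\beta}_1 .
\end{equation}
Minimizing over $b$ leaves a lasso with a weighted loss. The part of the residual along a PC with singular value $d_i$ receives weight $\{1+\tau d_i^2/(p\sigma^2)\}^{-1}$. Thus the dense vector $b$ can fit the leading PCs almost for free.

\begin{theorem}\label{thm:upper}
Fix $\eta\in(0,1)$, and let $k\to\infty$ and $p/k\to\infty$. Let $n$, $\Omega$ and $\sigma>0$ vary arbitrarily, subject to $\mathrm{rank}(\Omega)>D:=(1+\eta)^3L$. In \eqref{eq:lava} take
\[
\tau=\tau(D),\qquad \lambda=\frac{\sigma^2D}{\sqrt{(1+\eta)k\tau}} .
\]
Then
\[
\sup_{\norm{\beta^*}_0\le k}\PP\bigl(\norm{\hat\beta-\beta^*}_2^2>\tau\bigr)\to0 .
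\]
\end{theorem}

The estimator uses the sample PCs. It depends on $\Omega$ only through the number $\tau$.

\subsection{The ordinary lasso and other norms}

The next bound is non-asymptotic and holds for any norm $R$.

\begin{theorem}\label{thm:lasso}
Let $t>0$, and suppose that $\E\dist^2(\gamma,t\,\partial R(\beta^*))\le\Delta$ for $\gamma\sim N(0,I_p)$. Let $D=\df(\tau)>\Delta$, $\mu=\sqrt{\Delta/D}$ and $0<\epsilon<(1-\mu)/4$. Let $\hat\beta$ minimize $\frac12\norm{y-X\beta}_2^2+\lambda R(\beta)$, with $\lambda=(1+\epsilon)t\sigma^2\sqrt{D/\tau}$. Then, with probability at least $1-Ce^{-c\epsilon^2D}$,
\[
\norm{X(\hat\beta-\beta^*)}_2\le(1+\epsilon)\sigma\sqrt D,\qquad
\norm{\hat\beta-\beta^*}_2\le\frac{(1+\epsilon)^2}{4(1-\mu-4\epsilon)}\sqrt\tau .
\]
Here $C,c>0$ are universal constants.
\end{theorem}

For the lasso, take $t=\sqrt{2\log(p/k)}$. Then $\Delta=L+2k$ is valid, by \eqref{eq:tail} below. Choosing $D$ just above $\Delta$ gives the prediction error $(2+o(1))\sigma^2k\log(p/k)$, \emph{whatever the spectrum}, provided the rank allows this choice. Choosing $D=2\Delta$ and $\epsilon=0.005$ gives squared $\ell_2$ error at most $\tau(2\Delta)$.

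\section{Computational limits}\label{sec:lower}

\subsection{Simulating regression from noiseless measurements}

By \emph{$N$ noiseless measurements} of a unit vector $\theta\in\R^p$ we mean the pair $(A,A\theta)$, where $A\in\R^{N\times p}$ has independent $N(0,1)$ entries. Algorithms use real arithmetic and can draw Gaussian variables. Let $\PP_\theta$ be the law of $(X,y)$ in \eqref{eq:model} when $\beta^*=\sqrt\tau\,\theta$.

\begin{theorem}\label{thm:reduction}
For all $\eta,\delta\in(0,1)$ there are constants $C,K$ and a randomized polynomial-time algorithm with the following property. Its input is $\tau$, $\sigma$, the eigendecomposition of $\Omega$, and at most
\[
(1+\eta)\,\df(\tau)+C
\]
noiseless measurements of an unknown unit vector $\theta$. Its output is a pair $(X,y)$ whose law $\QQ_\theta$ satisfies
\begin{equation}\label{eq:contig}
\PP_\theta(\mathcal E)\le K\QQ_\theta(\mathcal E)+\delta,\qquad
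\QQ_\theta(\mathcal E)\le K\PP_\theta(\mathcal E)+\delta
\end{equation}
for every event $\mathcal E$. The constants depend only on $\eta$ and $\delta$.
\end{theorem}

No structure is assumed for $\theta$. The sample size $n$ may be far larger than the number of measurements used.

The idea is that a row with signal-to-noise ratio $s$ costs only the fraction $s/(1+s)$ of a measurement. We embed the measurements in a random subspace of the sample space, and then discard the subspace. Within a block of equally strong rows, rotation invariance reduces the comparison to three scalars. The weak rows may have any range of strengths, and for them the comparison reduces to one scalar.

\subsection{Optimality among efficient estimators}

For $k/p\to0$, noiseless $\ell_1$ minimization needs $(1+o(1))L$ measurements \cite{DT}. The following formalizes the common belief that this cannot be improved. We allow algorithms a polynomial amount of advice that depends only on $p$.

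\begin{hypothesis}
Let $k=\lfloor p^\alpha\rfloor$ with $\alpha\in(0,1)$, and fix $\eta,c>0$. For every polynomial-time algorithm that maps $N\le(1-\eta)L$ noiseless measurements to a unit vector $\hat\theta$,
\[
\inf_{\norm{\theta}_0\le k,\ \norm{\theta}_2=1}\PP(\hat\theta^T\theta\ge c)\to0\qquad(p\to\infty).
\]
\end{hypothesis}

Evidence comes from the closely related model with small noise. Gamarnik and Zadik \cite{GZ} establish an overlap gap when $N$ is a small multiple of $L$. Bandeira et al.\ \cite{BEH} prove a low-degree bound for testing, whose threshold approaches $L$ as $\alpha\to0$. Lattice methods handle noiseless data with discrete coefficients \cite{GZlattice}, but the hypothesis asks for arbitrary real coefficients.

\begin{corollary}\label{cor:main}
Assume the hypothesis. Let $k=\lfloor p^\alpha\rfloor$ and $n\le p^{O(1)}$, and fix $\eta,c\in(0,1)$. Let $\Omega,\sigma,\tau$ vary arbitrarily subject to $\df(\tau)\le(1-\eta)L$. Then every polynomial-time estimator, even one that knows $\Omega,\sigma,\tau$ and $k$, satisfies
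\[
\inf_{\norm{\beta^*}_0\le k,\ \norm{\beta^*}_2^2=\tau}\PP\bigl(\norm{\hat\beta-\beta^*}_2^2\le(1-c)\tau\bigr)\to0 .
\]
\end{corollary}

With Theorem~\ref{thm:upper}, this places the best efficient error between $(1-c)\,\tau((1-\eta)L)$ and $\tau((1+\eta)L)$, for all fixed $c,\eta>0$. The two ends agree to first order whenever $\tau((1+o(1))L)\sim\tau(L)$. This holds for the power law, and for $\Omega=I$ when $n/L$ stays away from $1$. If $\mathrm{rank}(\Omega)\le(1-\eta)L$, then $\tau$ is unrestricted and no efficient estimator has bounded worst-case error.

The corollary covers pcLasso with any efficiently computable $Z$ that keeps the problem convex. By Theorem~\ref{thm:lasso}, no such $Z$ gains more than a factor $2+o(1)$ in degrees of freedom over $Z=0$. Estimator \eqref{eq:lava} attains the limit.

\subsection{Comparison with best subset selection}

Without a time limit, strong components count for much more than one degree of freedom each.

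\begin{proposition}\label{prop:subset}
There is a universal $C$ such that the following holds. Suppose that $2k\le p$ and
\[
\sum_{i\ge2k}\log(1+\tau\omega_i/\sigma^2)\ge Ck\log(ep/k).
\]
Then best subset selection of size $k$ has $\norm{\hat\beta-\beta^*}_2^2\le2k\tau$ with probability at least $1-2e^{-k}$.
\end{proposition}

For example, let $\omega_i=e^{-i}$, $\sigma=1$, $n=\lceil2L\rceil$ and $k=\lfloor p^\alpha\rfloor$. The proposition applies with $\log\tau=2k+O(\sqrt L)=o(L)$. On the other hand, $\df(\tau)=\log\tau+O(1)$ for $1\le\tau\le e^n$. Under the hypothesis, the best efficient error is therefore $e^{(1+o(1))L}$, against $e^{o(L)}$ for exhaustive search.

\section{Discussion}

For efficient sparse estimation in this model, the spectrum acts through the single function $\df(\tau)$, which counts equivalent noiseless measurements. The principle extends beyond sparsity, since Theorems~\ref{thm:lasso} and~\ref{thm:reduction} allow any structure. If a norm is optimal up to a constant for noiseless weak recovery, then it is optimal for every spectrum, up to a constant in degrees of freedom. Some questions remain open.
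\begin{itemize}
\item \emph{Aligned signals.} Our loadings are independent of $\beta^*$. When $\beta^*$ is known to align with the leading PCs, a penalty such as that of pcLasso may do better. Corollary~\ref{cor:main} does not address that setting.
\item \emph{Several groups.} With a different $\Omega$ for each group of features, one expects a coupled system of equations. Our reduction does not extend directly.
\item \emph{The ordinary lasso.} We do not claim that the factor $2$ in its $\ell_2$ bound is necessary.
\end{itemize}

\appendix

\section{Proofs for Section~\ref{sec:upper}}

Replacing $(y,X,\beta)$ by $(y/\sigma,\sqrt\tau X/\sigma,\beta/\sqrt\tau)$, we may assume that $\sigma=\tau=1$. This multiplies $\Omega$ by $\tau/\sigma^2$ and $\lambda$ by $\sqrt\tau/\sigma^2$. Unmarked norms are Euclidean or operator norms. Put
\[
W=(I+\Omega)^{-1},\qquad B=\Omega W=I-W .
\]
Then $0\preceq B\preceq I$, $\tr B=D$ and $BW+B^2=B$. For $\zeta\sim N(0,1)$ and $t\ge0$,
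\begin{equation}\label{eq:tail}
\E(|\zeta|-t)_+^2=2e^{-t^2/2}\int_0^\infty u^2e^{-tu}\frac{e^{-u^2/2}}{\sqrt{2\pi}}\,du\le e^{-t^2/2}.
\end{equation}

We use three published results. In them, $g\sim N(0,I_n)$ and $\gamma\sim N(0,I_p)$ are independent, and $0\preceq M\preceq I$.
\begin{enumerate}
\item[(F1)] \cite[Theorem 11.1.5]{Ve} For a subset $\mathcal T$ of the unit sphere,
\[
\E\sup_{u\in\mathcal T}\bigl|\norm{M^{1/2}Gu}-\E\norm{M^{1/2}g}\bigr|\le C\,\E\sup_{u\in\mathcal T}|\gamma^Tu| .
\]
Also $|\E\norm{M^{1/2}g}-\sqrt{\tr M}|\le1$, by the Gaussian Poincar\'e inequality.
\item[(F2)] \cite{KL} $\E\norm{p^{-1}M^{1/2}GG^TM^{1/2}-M}\le C(\sqrt{\tr M/p}+\tr M/p)$.
\item[(F3)] (Gordon's inequality; see \cite{TOH}.) For compact sets $\mathcal U,\mathcal V$, continuous $\psi$ and real $x$,
\[
\PP\Bigl(\min_{u\in\mathcal U}\max_{v\in\mathcal V}\{v^TGu+\psi(u)\}<x\Bigr)
\le2\PP\Bigl(\min_{u\in\mathcal U}\max_{v\in\mathcal V}\{\norm ug^Tv+\norm v\gamma^Tu+\psi(u)\}\le x\Bigr).
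\]
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:upper}}

We build an approximate primal--dual witness, following the idea of Wainwright \cite{Wa}. All $O_P$ and $o_P$ terms are uniform in $\beta^*$, $n$ and $\Omega$. Let $t=\sqrt{2\log(p/k)}$, so that
\[
D=(1+\eta)^3kt^2,\qquad\lambda=(1+\eta)t\sqrt D,\qquad k=o(D),\qquad D^2/p=o(k).
\]
Set $\tilde X=W^{1/2}X=B^{1/2}G$, $\tilde y=W^{1/2}y$ and $H=\tilde X\tilde X^T/p-B$. Then
\[
(I+XX^T/p)^{-1}=W^{1/2}QW^{1/2},\qquad Q=(I+H)^{-1}.
\]
So $\hat\beta$ minimizes $\frac12(\tilde y-\tilde X\beta)^TQ(\tilde y-\tilde X\beta)+\lambda\norm\beta_1$. By (F2), with probability tending to one, $\norm H\le1/2$ and hence $\frac23I\preceq Q\preceq2I$.

\medskip\noindent\emph{Step 1: the fit on the true support.}
Fix a set $S$ of size $k$ that contains the support of $\beta^*$. Let $\tilde\beta$ minimize $\frac12\norm{\tilde y-\tilde X\beta}^2+\lambda\norm\beta_1$ among vectors supported on $S$. Put $h=(\tilde\beta-\beta^*)_S$ and $r=W^{1/2}w-\tilde X_Sh$. Optimality gives $\tilde X_S^Tr=\lambda s$ for some $s\in\partial\norm{\tilde\beta_S}_1$. Thus
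\[
\tilde X_S^T\tilde X_Sh=\tilde X_S^TW^{1/2}w-\lambda s .
\]
By (F1), the singular values of $\tilde X_S$ are $\sqrt D+O_P(\sqrt k)$. Moreover $\E\norm{\tilde X_S^TW^{1/2}w}^2=k\tr(BW)\le kD$, and $\lambda\norm s\le\lambda\sqrt k=D/\sqrt{1+\eta}$. Therefore
\begin{equation}\label{eq:h}
\norm h\le(1+\eta)^{-1/2}+o_P(1).
\end{equation}

\noindent\emph{Step 2: correlations off the support.}
Let $v=\norm{B^{1/2}r}=\norm{(BW)^{1/2}w-BG_Sh}$. We have
\begin{gather*}
\norm{(BW)^{1/2}w}^2=\tr(BW)+O_P(\sqrt D),\qquad
\norm{BG_S}\le\sqrt{\tr B^2}+O_P(\sqrt k),\\
\norm{G_S^TB(BW)^{1/2}w}=O_P(\sqrt{kD}).
\end{gather*}
The second bound is (F1), and the others follow from second moments. Expanding the square and using \eqref{eq:h} gives $v^2\le\tr(BW)+\tr B^2+o_P(D)=D+o_P(D)$.

Given $(G_S,w)$, the variables $z_j=\tilde x_j^Tr$, $j\notin S$, are independent $N(0,v^2)$. Let $\lambda_0=(1+\eta/2)t\sqrt D$ and $\xi^2=\sum_{j\notin S}(|z_j|-\lambda_0)_+^2$. With probability tending to one, $\lambda_0\ge tv$. Then \eqref{eq:tail} bounds the conditional mean of $\xi^2$ by $pv^2e^{-t^2/2}=kv^2$. Hence $\xi=O_P(\sqrt{kD})$.

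\medskip\noindent\emph{Step 3: the effect of using sample PCs.}
Write
\[
Hr=\frac1p\sum_{j\notin S}(\tilde x_j\tilde x_j^T-B)r+\frac\lambda p\tilde X_Ss-\frac kpBr .
\]
Given $(G_S,w)$, the terms of the sum are independent and centered. Each has second moment $Dv^2+\norm{Br}^2\le(D+1)v^2$. The last two terms have norms $O_P(D^{3/2}/p)$ and $O_P(k\sqrt D/p)$. Thus $\norm{Hr}^2=O_P(D^2/p)=o_P(k)$.

\medskip\noindent\emph{Step 4: $\hat\beta$ is close to $\tilde\beta$.}
Let $u=\hat\beta-\tilde\beta$. Optimality of $\hat\beta$ gives $\tilde X^TQ(r-\tilde Xu)=\lambda\hat s$ with $\hat s\in\partial\norm{\hat\beta}_1$. Since $Qr=r-QHr$,
\[
u^T\tilde X^TQ\tilde Xu=\lambda(s-\hat s_S)^Tu_S+\sum_{j\notin S}(z_ju_j-\lambda|u_j|)-u^T\tilde X^TQHr .
\]
The first term is nonpositive, because subgradients are monotone. The second is at most $\xi\norm u-(\lambda-\lambda_0)\norm{u_{S^c}}_1$. The third is at most $\frac12u^T\tilde X^TQ\tilde Xu+\norm{Hr}^2$. Hence
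\[
\tfrac13\norm{\tilde Xu}^2+\tfrac\eta2t\sqrt D\,\norm{u_{S^c}}_1\le\xi\norm u+\norm{Hr}^2 .
\]
Since $t\to\infty$, with probability tending to one we have $\xi\le\sqrt{tkD}$ and $\norm{Hr}^2\le k$. Suppose that $\norm u\ge\sqrt{k/D}$; otherwise $\norm u\le1/t$ already. The right side is then at most $2\sqrt{tkD}\,\norm u$. So $u/\norm u$ lies in the fixed set
\[
\mathcal T=\bigl\{x:\norm x=1,\ \norm{x_{S^c}}_1\le4\sqrt k/(\eta\sqrt t)\bigr\}.
\]
For $x\in\mathcal T$,
\[
|\gamma^Tx|\le\norm{\gamma_S}+t\norm{x_{S^c}}_1+\Bigl(\sum_j(|\gamma_j|-t)_+^2\Bigr)^{1/2}.
\]
By \eqref{eq:tail}, the expected supremum is at most $2\sqrt k+4\sqrt{kt}/\eta=o(\sqrt D)$. So (F1) gives $\norm{\tilde Xu}^2\ge\frac34D\norm u^2$ with probability tending to one. It follows that $\norm u\le8\sqrt{tk/D}\le8/\sqrt t\to0$.

Together with \eqref{eq:h}, this gives $\norm{\hat\beta-\beta^*}<1$ with probability tending to one. \qed

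\subsection{Proof of Theorem~\ref{thm:lasso}}

Let $\ell_0=(1+\epsilon)\sqrt D$, so that $\lambda=t\ell_0$. Put $\kappa=(1-\mu-4\epsilon)D$ and $f(h)=\lambda\max_{s\in\partial R(\beta^*)}s^Th$. We claim that, with the stated probability,
\begin{equation}\label{eq:cert}
\min_{\norm h=1}\ \max_{\norm{\rho-w}\le\ell_0}\{f(h)-\rho^TXh\}\ge\kappa .
\end{equation}
Condition on $w$ and apply (F3) with $v=-\Omega^{1/2}\rho$. The auxiliary objective is
\[
-g^T\Omega^{1/2}\rho+\norm{\Omega^{1/2}\rho}\,\gamma^Th+f(h).
\]
Take $\rho=W(w-\Omega^{1/2}g)$. Unconditionally, both $w-\rho$ and $\Omega^{1/2}\rho$ have law $N(0,B)$. Also
\[
-g^T\Omega^{1/2}\rho=g^TBg-g^T(BW)^{1/2}w
\]
has mean $D$. This quantity, $\norm{w-\rho}^2$ and $\norm{\Omega^{1/2}\rho}^2$ are Gaussian quadratic forms. Their matrices have operator norm $O(1)$ and squared Frobenius norm $O(D)$. By the Hanson--Wright inequality \cite{Ve}, outside an event of probability $Ce^{-c\epsilon^2D}$,
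\[
\norm{w-\rho}\le\ell_0,\qquad\ell:=\norm{\Omega^{1/2}\rho}\le\ell_0,\qquad-g^T\Omega^{1/2}\rho>(1-\epsilon)D .
\]
For unit $h$ we have $\ell\gamma^Th+f(h)\ge-\dist(-\ell\gamma,\lambda\partial R(\beta^*))$. The mean of this distance over $\gamma$ is an even convex function of $\ell$. It is therefore at most its value at $\ell_0$, which is at most $\ell_0\sqrt\Delta$. The distance is $\ell_0$-Lipschitz in $\gamma$, so it is at most $\ell_0(\sqrt\Delta+\epsilon\sqrt D)$ except with probability $e^{-\epsilon^2D/2}$. The auxiliary value then exceeds
\[
(1-\epsilon)D-(1+\epsilon)(\mu+\epsilon)D\ge\kappa ,
\]
which proves \eqref{eq:cert}.

Now let $h=\hat\beta-\beta^*$. Optimality and monotonicity of subgradients give $(w-Xh)^TXh\ge f(h)$. By \eqref{eq:cert} and homogeneity, $f(h)\ge\rho^TXh+\kappa\norm h$ for some $\rho$ within $\ell_0$ of $w$. Therefore
\[
\norm{Xh}^2+\kappa\norm h\le\ell_0\norm{Xh}.
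\]
This gives $\norm{Xh}\le\ell_0$ and $\norm h\le\ell_0^2/(4\kappa)$, as required. \qed

\section{Proofs for Section~\ref{sec:lower}}

\subsection{Proof of Theorem~\ref{thm:reduction}}

Rotate so that $\Omega$ is diagonal, and divide $y$ by $\sigma$. Let $s_i=\tau\omega_i/\sigma^2$. It suffices to simulate the pair $(G,y)$, where
\[
b=G\theta\sim N(0,I_n),\qquad y_i=\sqrt{s_i}\,b_i+w_i .
\]

\noindent\emph{Step 1: blocks.}
Call row $i$ \emph{weak} if $s_i\le\eta$ and \emph{strong} if $s_i>1/\eta$. For each remaining row, round $s_i$ up to the nearest value $s_i'$ of the form $\eta(1+\eta)^l$. This creates $J=J(\eta)$ possible \emph{middle} blocks, with one value of $s$ in each. Let $q_0$ be a constant to be chosen. Add $q_0$ dummy rows to each middle block, and add $q_0$ dummy rows with $s=\eta$ to the weak block.

We will simulate this enlarged model. The original model is recovered exactly by deleting the dummy rows and replacing each response $y_i'$ in a middle block by
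\[
\sqrt{s_i/s_i'}\;y_i'+\sqrt{1-s_i/s_i'}\;\zeta_i ,
\]
with fresh standard Gaussian $\zeta_i$. Randomized post-processing preserves \eqref{eq:contig}.

Each block will use its own measurements and its own randomness. The blocks are then independent under both laws.

\medskip\noindent\emph{Step 2: embedding measurements in a block.}
Consider a block of $q$ rows, and now write $G,b,y$ for its rows only. Let $O$ be a random $q\times m$ matrix with orthonormal columns, independent of the measurements. Given $m$ measurements $(A,A\theta)$ and a fresh Gaussian matrix $G'$, set
\[
G=OA+(I-OO^T)G' .
\]
Given $O$, the entries of $G$ are independent $N(0,1)$. So $G$ has the correct law and is independent of $O$. The algorithm knows the projection
\[
z=OO^Tb=O(A\theta).
\]
It will compute $y$ from $z$ and from random variables that, jointly with $O$, are independent of $G$. Under both the true and the simulated law, $G(I-\theta\theta^T)$ is then independent of $(b,y)$ and has the same distribution. So it remains to compare the two laws of $(b,y)$.

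Let $\delta'=\delta/(J+1)$. For each middle block and for the weak block we will find a \emph{good set}. It has probability at least $1-\delta'$ under both laws, and on it the likelihood ratio lies in $[1/K_0,K_0]$, where $K_0=K_0(\eta,\delta)$.

We use two facts about a $\chi_d$ variable. First, $\PP(|\chi_d-\sqrt d|>x+1)\le2e^{-x^2/2}$, by Gaussian concentration. Second, by Stirling's formula, the density of $\chi_d-\sqrt d$ converges to the $N(0,1/2)$ density, uniformly on compact sets. On any fixed interval it is therefore bounded above and away from zero, uniformly for large $d$.

\medskip\noindent\emph{Step 3: the strong block.}
Take $m=q$ and $O=I$. Then $b$ is known, and we simulate $y$ exactly.

\medskip\noindent\emph{Step 4: a middle block.}
Let $s$ be the common value and $a=s/(1+s)$, so that $\eta/2\le a\le1-\eta/3$. Take $m=\lceil aq\rceil$, and let $O$ be uniformly distributed. Output
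\[
y=\sqrt{1+s}\;T_1\frac z{\norm z},
\]
with an independent $T_1\sim\chi_q$.

Both laws of $(b,y)$ are invariant under simultaneous rotation of $b$ and $y$. So they have the same conditional law given the orbit, which is determined by
\[
T_1=\frac{\norm y}{\sqrt{1+s}},\qquad T_2=\frac{b^Ty}{\norm y},\qquad T_3=\Bigl\|b-T_2\frac y{\norm y}\Bigr\| .
\]
In the simulation, $T_2=\norm z$ and $T_3=\norm{b-z}$. Thus $T_1,T_2,T_3$ are independent, with laws $\chi_q$, $\chi_m$ and $\chi_{q-m}$.

In the true model, $y\sim N(0,(1+s)I)$, and $b$ given $y$ is $N(\sqrt s\,y/(1+s),(1-a)I)$. Thus
\[
T_1\sim\chi_q,\qquad T_2\mid T_1\sim N(\sqrt a\,T_1,1-a),\qquad T_3\sim\sqrt{1-a}\,\chi_{q-1},
\]
with $T_3$ independent of $(T_1,T_2)$.

Under both laws, the triple lies within $O_P(1)$ of the \emph{same} point
\[
\bigl(\sqrt q,\ \sqrt{aq},\ \sqrt{(1-a)q}\bigr),
\]
uniformly in $q$ and $a$. Take as good set a cube around this point, with half-width $M$ large enough in terms of $\delta'$. Then take $q_0$ large in terms of $M$ and $\eta$, so that $m$ and $q-m$ are also large. On the cube, both densities lie between positive constants that depend only on $M$ and $\eta$. This bounds the likelihood ratio.

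\medskip\noindent\emph{Step 5: the weak block.}
Let $\Lambda=\mathrm{diag}(s_i)$, $\bar s=\tr\Lambda\ge\eta q_0$ and $m=\lceil\bar s\rceil\le q$. Draw an $m\times q$ standard Gaussian matrix $\Gamma$. Choose $O$, as a function of $\Gamma$, so that its range contains the rows of $\Gamma\Lambda^{1/2}$.

Put $x=\Lambda^{1/2}b$. The algorithm does not know $x$, but it knows $\Gamma x=\Gamma\Lambda^{1/2}z$. Output
\[
y=\frac{\Gamma^T\Gamma x}{\norm{\Gamma x}} .
\]
Condition on $b$ and let $e=x/\norm x$. Since $\Gamma e$ is independent of $\Gamma(I-ee^T)$,
\[
y=\norm{\Gamma e}\,e+(I-ee^T)\Gamma^T\frac{\Gamma e}{\norm{\Gamma e}}
\]
is the sum of $\chi_m\,e$ and an independent standard Gaussian vector on $e^\perp$.

In the true model, $y=x+w$. This has the same conditional law, except that its coordinate along $e$ is $N(\norm x,1)$. The likelihood ratio is therefore the ratio of the $N(\norm x,1)$ and $\chi_m$ densities at $e^Ty$.

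Now $\norm x$ is a $1$-Lipschitz function of $b$, and $\E\norm x^2=\bar s$. So under both laws, $\norm x$ and $e^Ty$ lie within $O_P(1)$ of $\sqrt{\bar s}$. Take as good set the event that both lie within $M$ of $\sqrt{\bar s}$, for $M$ large. For $q_0$ large, both densities are bounded above and away from zero on this set, as before.

\medskip\noindent\emph{Step 6: conclusion.}
The product of the good sets has probability at least $1-\delta$ under both laws. On it, the likelihood ratio lies in $[1/K,K]$ with $K=K_0^{J+1}$. This gives \eqref{eq:contig}.

It remains to count measurements. A weak row costs $s_i$, a middle row costs $s_i'/(1+s_i')$, and a strong row costs $1$. In each case the cost is at most $(1+\eta)s_i/(1+s_i)$. The dummy rows and the ceilings add at most $(J+1)(q_0+1)$. The total is at most $(1+\eta)\df(\tau)+C$. All steps take polynomially many operations. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

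Suppose that, along a subsequence, the infimum is at least $c_1>0$. Apply Theorem~\ref{thm:reduction} with parameters $\eta/2$ and $\delta=c_1/2$. For large $p$ it uses at most
\[
(1+\eta/2)(1-\eta)L+C\le(1-\eta/2)L
\]
measurements. Run the estimator on its output. By \eqref{eq:contig}, for every $k$-sparse unit vector $\theta$,
\[
\norm{\hat\beta-\sqrt\tau\theta}^2\le(1-c)\tau
\]
with probability at least $c_1/(2K)$. On this event $\hat\beta\ne0$, and the cosine of the angle between $\hat\beta$ and $\theta$ is at least $\sqrt c$. Returning $\hat\beta/\norm{\hat\beta}$ contradicts the hypothesis. \qed

\subsection{Proof of Proposition~\ref{prop:subset}}

Normalize so that $\sigma=\tau=1$, and let $h=\hat\beta-\beta^*$. Its support lies in a set $T$ of size $2k$. Let $P_T$ be the projection onto the span of $X_T$. The inequality $\norm{Xh}^2\le2w^TXh$ gives $\norm{Xh}\le2\max_T\norm{P_Tw}$. A $\chi^2$ tail bound and a union bound over $T$ yield
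\[
\norm{Xh}^2\le x:=C_1k\log(ep/k)
\]
with probability at least $1-e^{-k}$.

For $j\in T$, let $d_{j,T}$ be the distance from column $j$ to the span of the other columns in $T$. That span is independent of column $j$ and has dimension at most $2k-1$. By eigenvalue interlacing,
\[
\PP(d_{j,T}^2\le x)\le e^{x/2}\,\E e^{-d_{j,T}^2/2}\le e^{x/2}\prod_{i\ge2k}(1+\omega_i)^{-1/2}.
\]
There are at most $2k(ep/2k)^{2k}$ pairs $(j,T)$. So if $C$ is large, all $d_{j,T}^2$ exceed $x$ with probability at least $1-e^{-k}$. Choosing $j$ to maximize $|h_j|$ gives
\[
x\ge\norm{Xh}^2\ge h_j^2d_{j,T}^2\ge\frac{x\norm h^2}{2k},
\]
so $\norm h^2\le2k$. \qed

\end{document}
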